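\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand\rr{{\mathbb R}}
\newcommand\EE{{\mathcal E}}
\newcommand\MM{{\mathcal M}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Ric{\operatorname{Ric}}
\def\e{\epsilon}
\def\wt{\widetilde}
\def\p{\partial}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Bernstein theorems at the stability constant of the catenoid in $\rr^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tam and Zhou proved that a complete $\frac2n$-stable minimal hypersurface in $\rr^{n+1}$ is a hyperplane or a catenoid if its curvature decays fast enough. We prove this with no additional hypothesis for $n=3,4$, as conjectured by Hong, Li and Wang, and under Euclidean volume growth for $n=5$. The statement is false for $n\ge6$, and there we find the optimal decay condition under Euclidean volume growth. In every dimension, the catenoid is the only complete $\frac2n$-stable minimal hypersurface with more than one end.
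\end{abstract}

\section{Introduction}

The catenoid limits how far stability can be weakened in a Bernstein theorem. We study the hypersurfaces which are at least as stable as the catenoid. Throughout, $X:M^n\to\rr^{n+1}$, $n\ge3$, is a connected two-sided minimal immersion without boundary, with unit normal $N$ and second fundamental form $A$. As in \cite{TZ}, $M$ is called {\it $\frac2n$-stable} if
\begin{equation}\label{stab}
\alpha\int_M|A|^2\phi^2\le\int_M|\nabla\phi|^2\quad\text{for all }\phi\in C_0^\infty(M),\qquad\text{where }\alpha=\frac{n-2}n.
\end{equation}
Most later papers call this $\frac{n-2}n$-stability.

Tam and Zhou \cite{TZ} showed that the catenoid satisfies (\ref{stab}). They also showed that a complete $\frac2n$-stable $M$ is a hyperplane or a catenoid if the integral of $|A|^{2\alpha}$ over the annulus of radii $R$ and $2R$ is $o(R^2)$. Cheng and Zhou \cite{CZ} proved that a complete $\frac2n$-stable $M$ with at least two ends is a catenoid if $|A|$ grows slowly, and they asked whether the growth condition is needed. Catino, Mari, Mastrolia and Roncoroni \cite{CMMR} removed it for $n=3$.

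More is known when $\alpha$ is replaced in (\ref{stab}) by a strictly larger constant. Hong, Li and Wang \cite{HLW}, building on Bellettini \cite{Be}, proved that $M$ is then flat if $n\le5$ and $M$ has Euclidean volume growth. For $n=3,4$, Ranieri \cite{Ra} removed the volume condition by combining \cite{HLW}, \cite{CZ} and \cite{Fl}. At the constant $\alpha$ itself, Hong, Li and Wang conjectured that hyperplanes and catenoids are the only complete examples for $3\le n\le5$. They proved this when $n=3$, $M$ lies in a slab, and $M$ has Euclidean volume growth.

We prove the conjecture for $n=3$ and $n=4$, see Theorem \ref{main}. For $n=5$ we prove it under Euclidean volume growth, see Theorem \ref{growth}; we have not been able to remove this assumption. The same theorem shows that, in every dimension and under Euclidean volume growth, the rate $o(R^2)$ of \cite{TZ} can be relaxed to $o(R^{n-2\alpha})$. This rate is optimal for $n\ge6$, see Proposition \ref{example}. We also answer the question of Cheng and Zhou in all the remaining dimensions, see Theorem \ref{ends}.

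The main difficulty is that the $\e$-regularity theorem of \cite{Be,HLW} is false at the constant $\alpha$, as a shrinking catenoid shows. We prove that it becomes true, under a volume bound, once the catenoid itself is excluded. The theorem on ends shows that no other complete example contains an almost catenoidal neck. This gives a lower bound for the error term in Simons' inequality wherever the curvature is spread over its natural scale. Elsewhere the Sobolev inequality controls the curvature.

In \S2 we discuss the error term in Simons' inequality. In \S3 we treat hypersurfaces with more than one end. The curvature estimate is proved in \S4 and the volume estimates in \S5. In \S6 we prove the classification theorems and give the examples.

\section{Simons' equation and its error term}

In this section we fix notation and collect some local computations. We write $B_r(y)$ for a ball in $\rr^{n+1}$, $B_r=B_r(0)$, and $\omega_n$ for the volume of the unit ball of $\rr^n$. The intrinsic ball about a fixed point $p\in M$ is $D(R)$. Volumes and integrals over subsets of $\rr^{n+1}$ are taken over their preimages in $M$. We put $L=\Delta+\alpha|A|^2$.

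We use the following standard facts. By \cite{FS}, (\ref{stab}) is equivalent to the existence of $u>0$ with $Lu=0$, and to the existence of $u>0$ with $Lu\le0$. So it passes to coverings. If a covering of $M$ is an embedded hyperplane or catenoid, the covering map is injective, and $M$ is that hypersurface. By \cite{MS},
\begin{equation}\label{sob}
\|\phi\|_{L^{2n/(n-2)}}\le c(n)\|\nabla\phi\|_{L^2}
\end{equation}
for compactly supported $\phi$. In particular, if $M$ is complete, its intrinsic unit balls have volume bounded below.

Let $(M_j,p_j)$ be complete, with $X_j(p_j)$ bounded and $|A_j|$ uniformly bounded on the intrinsic balls of each fixed radius about $p_j$. Then a subsequence has a complete minimal {\it pointed limit} $X_\infty:M_\infty\to\rr^{n+1}$. Each compact domain of $M_\infty$ has, for large $j$, embeddings $\iota_j$ into $M_j$ such that $X_j\circ\iota_j\to X_\infty$ smoothly.

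On the set $\{A\ne0\}$ put
$$
E=|\nabla A|^2-\Big(1+\frac2n\Big)|\nabla|A||^2,\qquad \EE=\alpha|A|^{2\alpha-2}E,
$$
and let $E=\EE=0$ elsewhere. Simons' equation reads $|A|\Delta|A|+|A|^4=\frac2n|\nabla|A||^2+E$.

\begin{thm}[{\cite[Lemma 3.1 and Theorem 3.1]{TZ}}]\label{tz}
One has $E\ge0$. If $M$ is complete and not flat, and $E\equiv0$, then $M$ is a catenoid.
\end{thm}

For smooth $u$ and compactly supported Lipschitz $\phi$, inserting $u\phi$ in (\ref{stab}) gives
\begin{equation}\label{uLu}
\int_M\phi^2\,uLu\le\int_Mu^2|\nabla\phi|^2.
\end{equation}
The next lemma is essentially contained in \cite[\S4]{TZ}.

\begin{lem}\label{basic}
Let $M$ be $\frac2n$-stable and $w=|A|^\alpha$. Then $w\in W^{1,2}_{loc}$, $Lw\ge0$ weakly, and for compactly supported Lipschitz $\phi$,
\begin{align}
\int_M\EE\phi^2&\le\int_Mw^2|\nabla\phi|^2,\label{gain}\\
\int_M|\nabla w|^2\phi^2&\le2\int_M|A|^2w^2\phi^2+4\int_Mw^2|\nabla\phi|^2.\label{cacc}
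\end{align}
\end{lem}

\begin{proof}
Let $w_\e=(|A|^2+\e)^{\alpha/2}$. Since $\frac12\Delta|A|^2=|\nabla A|^2-|A|^4$ and $2-\alpha=1+\frac2n$, we have
$$
Lw_\e\ge\frac{\alpha w_\e E}{|A|^2+\e}\ge0.
$$
Now (\ref{uLu}) and Fatou's lemma give (\ref{gain}). Multiplying $Lw_\e\ge0$ by $w_\e\phi^2$ and integrating by parts gives (\ref{cacc}) for $w_\e$. Let $\e\to0$.
\end{proof}

\begin{lem}\label{algebra}
Let $U\subset M$ be open.
\begin{itemize}
\item[(i)] If $A$ has a nonzero eigenvalue of multiplicity $n-1$ at each point of $U$, then $E=0$ on $U$.
\item[(ii)] Let $S\subset\rr^{n+1}$ be a linear subspace and $\rho=\operatorname{dist}(X,S)$. Suppose that on $U$ we have $\rho>0$, and that $X$ and all vectors of $S$ are tangent to $M$. Then on $U$ the rank of $A$ is at most $n-1-\dim S$, and $E\ge(2-\frac2n)\rho^{-2}|A|^2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $h_{ijk}$ be the components of $\nabla A$ in an orthonormal frame which diagonalizes $A$ at the given point. They are totally symmetric and trace free.

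(i) Locally $A=\lambda(g-n\,e_1\otimes e_1)$, so $h_{ijk}=(e_k\lambda)\delta_{ij}$ for $i,j\ge2$. Given $k\ge2$, choose $i\ge2$ with $i\ne k$. Then $e_k\lambda=h_{iik}=h_{iki}=0$. Up to permutations, the only components left are $h_{ii1}=e_1\lambda$ for $i\ge2$, and $h_{111}=-(n-1)e_1\lambda$. Hence $|\nabla A|^2=(n-1)(n+2)(e_1\lambda)^2$, while $|\nabla|A||^2=n(n-1)(e_1\lambda)^2$.

(ii) Differentiating $\langle X,N\rangle=0$ and $\langle v,N\rangle=0$ for $v\in S$, we see that $A$ annihilates $X$ and $S$. This bounds the rank. Let $Y$ be the component of $X$ orthogonal to $S$. For tangent $Z$ we have $\nabla_ZY-Z\in S$, so
$$
(\nabla_YA)Z=(\nabla_ZA)Y=-A(\nabla_ZY)=-AZ.
$$
Take $e_1=Y/\rho$ and put $T_k=h_{kkk}^2+3\sum_{i\ne k}h_{iik}^2$, so that $|\nabla A|^2\ge\sum_kT_k$. Since $h_{kkk}^2\le(n-1)\sum_{i\ne k}h_{iik}^2$,
$$
T_k\ge\Big(1+\frac2n\Big)\sum_ih_{iik}^2\ge\Big(1+\frac2n\Big)(e_k|A|)^2.
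$$
For $k=1$ we have $h_{111}=0$ and $T_1=3\rho^{-2}|A|^2=3(e_1|A|)^2$. Summing over $k$ gives the bound for $E$.
\end{proof}

\section{Ends and catenoid}

In this section we remove the growth condition from \cite{CZ}. The harmonic function $f$ below is that of Cao, Shen and Zhu \cite{CSZ}, and the test function $|\nabla f|^{\frac{n-2}{n-1}}$ is that of \cite{LW,CZ}. The new point is the estimate (\ref{fgrowth}), which requires no bound on the curvature.

\begin{thm}\label{ends}
A complete $\frac2n$-stable minimal hypersurface in $\rr^{n+1}$, $n\ge3$, with at least two ends is a catenoid.
\end{thm}

\begin{proof}
The case $n=3$ is \cite[Theorem 1.13]{CMMR}. Let $n\ge4$, and put $\beta=\frac{n-2}{n-1}$ and $q=\frac1{n-2}<1$.

Choose a smooth $\chi:M\to[0,1]$ which is locally constant outside a compact set, and equals $0$ on one end and $1$ on another. Let $\Omega_i$ be an exhaustion by smooth bounded domains. Solve $\Delta v_i=-\Delta\chi$ in $\Omega_i$ with $v_i=0$ on $\p\Omega_i$, and extend $v_i$ by zero. Then $|v_i|\le1$ and $\|\nabla v_i\|_2\le\|\nabla\chi\|_2$. A subsequence converges locally smoothly to a function $v$, which lies in $L^{2n/(n-2)}$ by (\ref{sob}). Every end has infinite volume, so the harmonic function $f=\chi+v$ is not constant.

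Let $C_0=\int_M|\Delta\chi|$. If $\psi$ is Lipschitz, vanishes outside $\Omega_i$, and $|\psi|\le1$, then $\int\langle\nabla v_i,\nabla\psi\rangle\le C_0$. For $t>0$, the choice $\psi=\operatorname{sgn}(v_i)\big((|v_i|+t)^{1-q}-t^{1-q}\big)$ gives
\begin{equation}\label{f1}
\int_M\frac{|\nabla v_i|^2}{(|v_i|+t)^q}\le\frac{C_0}{1-q}.
\end{equation}
Assume $X(p)=0$ and let $\zeta=(1+|X|^2/R^2)^{-\frac{n-2}2}$. From $\Delta|X|^2=2n$ and $|\nabla|X|^2|\le2|X|$ we get
$$
-\Delta\zeta\ge n(n-2)R^{-2}(1+|X|^2/R^2)^{-\frac{n+2}2}.
$$
Take $\psi=\zeta v_i(v_i^2+t^2)^{-1/2}$, discard the nonnegative term containing $|\nabla v_i|^2$, and let $t\to0$. We obtain $\int|v_i|(-\Delta\zeta)=\int\langle\nabla|v_i|,\nabla\zeta\rangle\le C_0$. Hence
\begin{equation}\label{f2}
\int_{D(R)}|v_i|\le CR^2.
\end{equation}
Since $q\beta=1-\beta$, H\"older's inequality gives
$$
\int_{D(R)}|\nabla v_i|^{2\beta}\le\Big(\int_M\frac{|\nabla v_i|^2}{(|v_i|+t)^q}\Big)^\beta\Big(\int_{D(R)}(|v_i|+t)\Big)^{1-\beta}.
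$$
Use (\ref{f1}) and (\ref{f2}), let $t\to0$, and then let $i\to\infty$. The result is
\begin{equation}\label{fgrowth}
\int_{D(R)}|\nabla f|^{2\beta}\le CR^{\frac2{n-1}}\qquad\text{for }R\ge1.
\end{equation}

A trace free symmetric endomorphism $T$ satisfies $|T\xi|^2\le\frac{n-1}n|T|^2|\xi|^2$. If equality holds with $T\ne0$ and $\xi\ne0$, then $T$ has a nonzero eigenvalue of multiplicity $n-1$. In particular
$$
F=\frac{n-1}n|A|^2|\nabla f|^2-|A\nabla f|^2\ge0.
$$
Let $u=(|\nabla f|^2+\e)^{\beta/2}$. Since $\Ric=-A^2$ and $2-\beta=\frac n{n-1}$, Bochner's formula gives
$$
\frac{\Delta u}{\beta u}=\frac{|\nabla^2f|^2-|A\nabla f|^2}{|\nabla f|^2+\e}-\frac n{n-1}\frac{|\nabla^2f(\nabla f)|^2}{(|\nabla f|^2+\e)^2}\ge-\frac{|A\nabla f|^2}{|\nabla f|^2+\e}.
$$
As $\alpha=\frac{n-1}n\beta$, it follows that $Lu\ge\beta uF/(|\nabla f|^2+\e)$. Apply (\ref{uLu}) with $\phi=1$ on $D(R)$, $\phi=0$ outside $D(2R)$, and $|\nabla\phi|\le1/R$. Let $\e\to0$ and then $R\to\infty$. By (\ref{fgrowth}), $F=0$ on $\{\nabla f\ne0\}$, and this open set is dense by unique continuation. Lemma \ref{algebra}(i) and continuity give $E=0$ on $\{A\ne0\}$. Since $M$ has two ends it is not flat, so it is a catenoid by Theorem \ref{tz}.
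\end{proof}

\begin{cor}\label{neck}
Let $M_j$ be complete $\frac2n$-stable minimal hypersurfaces whose pointed limit is a catenoid. Then $M_j$ is a catenoid for all large $j$.
\end{cor}

\begin{proof}
Let $\Gamma\subset\{x_{n+1}=0\}$ be the waist of the limit, and let $W\cong\mathbb S^{n-1}\times[-1,1]$ be a collar of $\Gamma$. Since $W$ is simply connected, $\iota_j:W\to M_j$ lifts to an embedding into the universal cover $\wt M_j$. The image $\Gamma_j$ of $\Gamma$ divides $\wt M_j$ into two components, each containing half of the collar. If one of them were bounded, the maximum principle would give $|x_{n+1}|\le\max_{\Gamma_j}|x_{n+1}|$ on it. This is impossible for large $j$, because the right side tends to zero while each half of the collar reaches a fixed height. So $\wt M_j$ has at least two ends, and Theorem \ref{ends} applies.
\end{proof}

\section{Concentration of curvature}

In this section we prove the curvature estimate. The proof combines Federer's dimension reduction with an induction on the density, two familiar devices of regularity theory (see \cite{Si,Wi}). Let $\MM$ be the class of properly immersed $\frac2n$-stable minimal hypersurfaces in $\rr^{n+1}$ which are {\it not} catenoids. It is invariant under translations and dilations.

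\begin{defn}
Let $0<\Theta<\infty$. A {\rm $\Theta$-sequence} is a sequence $M_j\in\MM$ which converges to a varifold $V$ with $\|V\|(B_r(y))\le\Theta\omega_nr^n$ for all $y$ and $r$. It is called
\begin{itemize}
\item {\rm flat} if $\vol(B_R\cap\{|A_j|>t\})\to0$ for all $R,t>0$;
\item {\rm null} if $\int_{B_K\cap\{1/K\le|A_j|\le K\}}\EE_j\to0$ for all $K>1$.
\end{itemize}
A point $y$ is a {\rm blow-up point} if, along a subsequence, there are $x_j\in M_j$ with $X_j(x_j)\to y$ and $|A_j|(x_j)\to\infty$. The set of blow-up points is denoted by $Z$.
\end{defn}

By (\ref{stab}), every $\Theta$-sequence satisfies
\begin{equation}\label{L2}
\sup_j\int_{B_R}(1+|A_j|^2)<\infty\qquad\text{for every }R.
\end{equation}
Near a point outside $Z$, after passing to a subsequence, $M_j$ consists of a fixed number of graphs which converge smoothly. We call their limits {\it sheets}. Near that point $V$ is the sum of the sheets.

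We recall some consequences of Allard's compactness theorem and the monotonicity formula \cite{Si}. The limit $V$ is a stationary integral varifold, and its density satisfies $1\le\Theta_V(y)\le\Theta$ for $y\in Z$. If $\Theta_V(0)=\Theta$, then $V$ is a cone, and its {\it spine} $S=\{\Theta_V=\Theta\}$ is the linear subspace of translations preserving $V$. In this case almost every tangent plane $T_xV$ contains $x$ and $S$, so $\dim S\le n$. The spine of a tangent cone of $V$ at a point $y$ of its support then contains $S$ and $y$.

\begin{lem}\label{cone}
Consider a $\Theta$-sequence with $\Theta_V(0)=\Theta$ and $Z\subset S$. If $\dim S=n$, or the sequence is null, or $n\le5$, then the sequence is flat.
\end{lem}

\begin{proof}
Suppose first that $S=\{x_{n+1}=0\}$. By varifold convergence, the components $N_1,\dots,N_n$ of the normal of $M_j$ tend to zero locally in $L^2$. Let $\phi$ be a cutoff function equal to $1$ on $B_R$. Multiply $\Delta N_i=-|A_j|^2N_i$ by $\phi^2\max\{-\tau,\min\{\tau,N_i\}\}$ and integrate. By (\ref{L2}),
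$$
\int_{\{|N_i|<\tau\}}|\nabla N_i|^2\phi^2\le\tau\int\big(|A_j|^2\phi^2+2|A_j||\phi||\nabla\phi|\big)\le C\tau.
$$
We have $|A_j|^2=\sum_{i\le n+1}|\nabla N_i|^2$ and $\sum_{i\le n+1}N_i\nabla N_i=0$. So for small $\tau$, $|A_j|^2\le2\sum_{i\le n}|\nabla N_i|^2$ at points where $|N_1|,\dots,|N_n|<\tau$. Therefore
$$
\limsup_j\vol(B_R\cap\{|A_j|>t\})\le C\tau t^{-2}.
$$
Letting $\tau\to0$ shows that the sequence is flat.

Now let $m=n-\dim S\ge1$. Then $\|V\|(S)=0$, so it is enough to prove that $A=0$ on every sheet in $U=\rr^{n+1}\setminus S$. Lemma \ref{algebra}(ii) applies to these sheets. If the sequence is null, then $E=0$ on each sheet, and hence $A=0$.

For $n\le5$ we use a version of Simons' argument for cones; compare \cite{HLW}. If $m\le2$, then $A$ is trace free of rank at most one, so $A=0$. Let $m\ge3$ and suppose that some sheet is not flat. Along a subsequence, the measures $|A_j|^{2\alpha}\,d\!\vol$ converge on $U$ to a Radon measure $\mu\ne0$. Locally $\mu$ is the sum of the measures $|A|^{2\alpha}\,d\!\vol$ of the sheets. Each sheet is locally invariant under dilations and under translations in $S$. Thus $\mu$ is $S$-invariant and homogeneous of degree $n-2\alpha$. If $x_S$ is the projection of $x$ to $S$, the image of $\mu$ under $x\mapsto(x_S,\rho)$ is therefore a positive multiple of $\rho^{m-1-2\alpha}dx_S\,d\rho$. By (\ref{gain}), Fatou's lemma and Lemma \ref{algebra}(ii),
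$$
\alpha\Big(2-\frac2n\Big)\int\rho^{-2}\phi^2\,d\mu\le\int|\overline\nabla\phi|^2\,d\mu\qquad\text{for }\phi\in C_0^\infty(U),
$$
where $\overline\nabla$ is the Euclidean gradient. Take $\phi=\phi_1(x_S/T)\phi_2(\rho)$ and let $T\to\infty$. Since the constant in the one dimensional Hardy inequality is sharp, we obtain
$$
\alpha\Big(2-\frac2n\Big)\le\frac{(m-2-2\alpha)^2}4.
$$
For $n=3,4,5$ the left side is $\frac49,\frac34,\frac{24}{25}$. As $3\le m\le n$, the right side is at most $\frac1{36},\frac14,\frac{81}{100}$, respectively. This is a contradiction.
\end{proof}

\begin{lem}\label{reduce}
Let $y$ be a blow-up point of a $\Theta$-sequence with limit $V$. If the sequence is null or $n\le5$, then there is a flat $\Theta_V(y)$-sequence which has a blow-up point.
\end{lem}

\begin{proof}
Choose $r_k\to0$ so that $r_k^{-1}(V-y)$ converges to a tangent cone. If $j_k$ increases fast enough along the subsequence which defines the blow-up point, then $r_k^{-1}(M_{j_k}-y)$ converges to this cone and has $0$ as a blow-up point. It is also null if $M_j$ is null. It is a $\Theta_V(y)$-sequence whose limit has density $\Theta_V(y)$ at $0$.

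If all its blow-up points lie in the spine, it is flat by Lemma \ref{cone}. Otherwise repeat the construction at a blow-up point outside the spine. The density does not increase, and the dimension of the spine increases. So the process stops after finitely many steps.
\end{proof}

The next lemma is the main step.

\begin{lem}\label{key}
Suppose that every null $\Theta$-sequence is flat. Then there is $\Theta'>\Theta$ such that no flat $\Theta'$-sequence has a blow-up point.
\end{lem}

\begin{proof}
Let $\eta=\eta(n)>0$ be a small number, to be fixed in Step 2. We write $c$ for constants which depend only on $n$, and not on $\eta$. We write $C$ for constants which may also depend on $\eta$, $\Theta$ and the number $K$ of Step 1.

\smallskip
{\it Step 1.} There is $K\ge4$ with the following property. If $M\in\MM$, $y\in\rr^{n+1}$ and $s>0$ satisfy $\vol(B_{Ks}(y))\le(\Theta+\frac1K)\omega_n(Ks)^n$ and
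\begin{equation}\label{heavy}
\vol\big(B_{2s}(y)\cap\{|A|>1/s\}\big)>\eta s^n,
\end{equation}
then
\begin{equation}\label{lower}
\int_{B_{Ks}(y)\cap G_s}\EE\ge K^{-1}s^{n-2-2\alpha},\qquad\text{where }G_s=\{K^{-1}\le s|A|\le K\}.
\end{equation}
Indeed, the statement is invariant under translations and dilations. If it failed for every $K=j$, we would have counterexamples $M_j$ with $y=0$ and $s=1$. By monotonicity, a subsequence would be a $\Theta$-sequence. It would be null but not flat, contrary to the hypothesis.

Call a ball {\it admissible} for $M$ if $\vol(B_r(y))\le(\Theta+\frac1K)\omega_nr^n$ for every ball $B_r(y)$ contained in it.

\smallskip
{\it Step 2.} If $B_{3r}(y)$ is admissible for $M\in\MM$, then $w=|A|^\alpha$ satisfies
\begin{equation}\label{reverse}
\int_{B_r(y)}\big(|A|^2w^2+|\nabla w|^2\big)\le Cr^{-2}\int_{B_{3r}(y)}w^2.
\end{equation}
To prove this, assume $y=0$ and $r=1$. Fix a cutoff function $0\le\phi\le1$ which is supported in $B_{3/2}$ and equals $1$ on $B_1$. Let $s$ range over the numbers $2^{-l}s_0$, $l=0,1,\dots$, where $s_0=\frac1{4K}$. Put
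$$
v_s=\min\big\{(w-s^{-\alpha})_+,\ (2^\alpha-1)s^{-\alpha}\big\}.
$$
Thus $v_s$ vanishes where $|A|\le1/s$ and is constant where $|A|\ge2/s$. For each $s$ choose a maximal $s$-separated set $\{y_i\}\subset\rr^{n+1}$, and Lipschitz functions $\psi_i$ supported in $B_{2s}(y_i)$ with $\sum\psi_i^2=1$ and $\sum|\overline\nabla\psi_i|^2\le cs^{-2}$. Only those $i$ for which $B_{2s}(y_i)$ meets $B_{3/2}$ matter. For these, the balls $B_{Ks}(y_i)$ lie in $B_2$, and they overlap at most $C$ times.

If (\ref{heavy}) fails at $y_i$, then $v_s\phi\psi_i$ vanishes outside a set of volume at most $\eta s^n$. By H\"older's inequality and (\ref{sob}),
$$
s^{-2}\int(v_s\phi\psi_i)^2\le c\eta^{2/n}\int|\nabla(v_s\phi\psi_i)|^2.
$$
If (\ref{heavy}) holds at $y_i$, then admissibility and (\ref{lower}) give
$$
s^{-2}\int(v_s\phi\psi_i)^2\le Cs^{n-2-2\alpha}\le C\int_{B_{Ks}(y_i)\cap G_s}\EE.
$$
Sum over $i$. The derivatives of the $\psi_i$ contribute at most $c\eta^{2/n}s^{-2}\int v_s^2\phi^2$, which we absorb on the left by taking $\eta$ small. Hence
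\begin{equation}\label{level}
s^{-2}\int v_s^2\phi^2\le c\eta^{2/n}\int\big(|\nabla v_s|^2\phi^2+v_s^2|\nabla\phi|^2\big)+C\int_{B_2\cap G_s}\EE.
\end{equation}

Next we sum over $s$. We have $\sum_s|\nabla v_s|^2\le|\nabla w|^2$ almost everywhere, and $\sum_sv_s^2\le w^2$. Each point lies in at most $1+2\log_2K$ of the sets $G_s$. At a point where $|A|\ge2/s_0$, one value of $s$ satisfies $2/s\le|A|<4/s$, and for this value $|A|^2w^2\le cs^{-2}v_s^2$. At all other points $|A|^2w^2\le Cw^2$. Finally, $\int_{B_2}\EE\le c\int_{B_3}w^2$ by (\ref{gain}). So (\ref{level}) gives
$$
\int|A|^2w^2\phi^2\le c\eta^{2/n}\int|\nabla w|^2\phi^2+C\int_{B_3}w^2.
$$
Fix $\eta$ so that also $c\eta^{2/n}\le\frac14$ in this inequality. Together with (\ref{cacc}), it proves (\ref{reverse}).

\smallskip
{\it Step 3.} Consider the scale invariant quantity $b(y,r)=r^{2\alpha-n}\int_{B_r(y)}w^2$. There is $\e>0$ such that, if $B_r(y)$ is admissible for $M\in\MM$ and $b(y,r)\le\e$, then
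\begin{equation}\label{morrey}
b(y,r')\le C\,b(y,r)\qquad\text{for all }0<r'\le r.
\end{equation}
To prove this, assume $B_r(y)=B_3$, and put
$$
I(t)=t^{-n}\int_{B_t}w,\qquad J(t)=\Big(t^{-n}\int_{B_t}w^2\Big)^{1/2},\qquad\sigma=\frac1{1+\alpha}.
$$
Let $0<t\le1$. Since $\Delta w\ge-|A|^2w$, the monotonicity formula gives $I'(t)\ge-\frac12t^{1-n}\int_{B_1}|A|^2w$ in the sense of distributions. By H\"older's inequality and (\ref{reverse}),
$$
\int_{B_1}|A|^2w\le C\Big(\int_{B_1}|A|^2w^2\Big)^{\frac{2+\alpha}{2+2\alpha}}\le CJ(3)^{1+\sigma}.
$$
Therefore
\begin{equation}\label{mean}
I(t)\le CJ(3)\big(1+t^{2-n}J(3)^\sigma\big).
\end{equation}
For compactly supported $f$ and any $\tau>0$, interpolation and (\ref{sob}) give
$$
\|f\|_2\le\tau t\|\nabla f\|_2+c(n,\tau)\,t^{-n/2}\|f\|_1.
$$
Let $f$ be $w$ times a cutoff function which equals $1$ on $B_{t/2}$ and is supported in $B_t$. By (\ref{reverse}), $t\|\nabla f\|_2\le Ct^{n/2}J(3t)$. Choosing $\tau$ small, we get
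$$
J(t/2)\le\tfrac12J(3t)+CI(t).
$$
Apply this with $t=1,6^{-1},\dots,6^{1-k}$, and use (\ref{mean}). With $\theta=6^{-k}$ we obtain
$$
J(3\theta)\le C_1J(3)\big(1+\theta^{2-n}J(3)^\sigma\big),
$$
where $C_1$ does not depend on $k$. Fix $k$ so that $2C_1\theta^\alpha\le1$. Then fix $\e$ so that $b(0,3)\le\e$ implies $J(3)^\sigma\le\theta^{n-2}$. Since $b(0,t)=t^{2\alpha}J(t)^2$, we conclude that $b(0,3\theta)\le b(0,3)$. This can be iterated by scaling, and (\ref{morrey}) follows with $C=\theta^{-n}$.

\smallskip
{\it Step 4.} Let $\Theta'=\Theta+\frac1{2K}$, and let $M_j$ be a flat $\Theta'$-sequence. Every fixed ball $B_R$ is admissible for large $j$. Indeed, for $T\ge R$, monotonicity bounds the volume ratio of every ball contained in $B_R$ by $\vol(B_{T+R})/(\omega_nT^n)$. The upper limit of this quantity is at most $\Theta'(1+R/T)^n$, which is less than $\Theta+\frac1K$ for large $T$.

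Since $\alpha<1$, flatness and (\ref{L2}) imply $\int_{B_R}|A_j|^{2\alpha}\to0$ for every $R$. By (\ref{morrey}), $b_j(y,r)\to0$ uniformly for $r\le1$ and $y$ in a bounded set.

Suppose that there is a blow-up point, and let $x_j$ be as in its definition. Let $p_j$ maximize $|A_j|(x)\big(1-d(x,x_j)\big)$ on the intrinsic unit ball about $x_j$, and put $\lambda_j=|A_j|(p_j)$. Then $\lambda_j\to\infty$, $X_j(p_j)$ is bounded, and for large $j$ we have $|A_j|\le2\lambda_j$ within intrinsic distance $2/\lambda_j$ of $p_j$. By interior estimates, $|A_j|\ge\lambda_j/2$ on an intrinsic ball about $p_j$ of radius comparable to $1/\lambda_j$. So $b_j(X_j(p_j),1/\lambda_j)$ is bounded away from zero, a contradiction.
\end{proof}

\begin{thm}\label{regular}
For every $n\ge3$ and every $\Theta$, a flat $\Theta$-sequence has no blow-up point. If $n\le5$, no $\Theta$-sequence has a blow-up point.
\end{thm}

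\begin{proof}
The second assertion follows from the first by Lemma \ref{reduce}. The first holds for $\Theta<1$, and if it holds for some $\Theta$ then it holds for all smaller values. Let $\Theta_*$ be the supremum of the values for which it holds, and suppose $\Theta_*<\infty$. By Lemma \ref{key}, we reach a contradiction once we show that every null $\Theta_*$-sequence is flat. Let $M_j$ be such a sequence.

Suppose $Z\ne\emptyset$. By Lemma \ref{reduce} and the definition of $\Theta_*$, we have $\Theta_V(y)=\Theta_*$ for every $y\in Z$. After a translation, $0\in Z\subset S$. The sequence is then flat by Lemma \ref{cone}.

Suppose that $Z=\emptyset$ and that the sequence is not flat. Along a subsequence there are $p_j\in M_j$ with $X_j(p_j)$ bounded and $|A_j|(p_j)\ge t>0$. A pointed limit of $(M_j,p_j)$ is complete and not flat. It has $E\equiv0$, because the sequence is null. By Theorem \ref{tz} it is a catenoid. By Corollary \ref{neck} some $M_j$ is then a catenoid, which contradicts $M_j\in\MM$.
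\end{proof}

\section{Volume growth}

We say that a complete $M$ has {\it Euclidean volume growth} if
$$
\Theta(M)=\liminf_{R\to\infty}\frac{\vol D(R)}{\omega_nR^n}<\infty.
$$
The following lemma is due to Florit-Simon \cite{Fl}. We include the short proof given by Liu \cite{Liu}.

\begin{lem}\label{extrinsic}
If $\Theta(M)<\infty$, then $X$ is proper and $\vol(B_r(y))\le\Theta(M)\omega_nr^n$ for all $y$ and $r$.
\end{lem}

\begin{proof}
The tangential part of $X-y$ has divergence $n$ and length at most $|X-y|$. So its flow is complete. At time $t>0$ the flow multiplies volume by $e^{nt}$ and maps $D(a)\cap B_r(y)$ into $D(a+e^tr)$. Thus $\vol(D(a)\cap B_r(y))\le e^{-nt}\vol D(a+e^tr)$. Let $t\to\infty$ along a suitable sequence, and then let $a\to\infty$. Properness follows from the lower bound for the volume of intrinsic unit balls.
\end{proof}

The next proposition is proved by the $\mu$-bubble method of Chodosh and Li \cite{CL} and of Chodosh, Li, Minter and Stryker \cite{CLMS}. It is stated in \cite[Proposition 1.10]{HLW} for constants larger than $\alpha$; see also \cite{Ra}. The argument needs no new idea at the constant $\alpha$, but we give the computation.

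\begin{prop}\label{volume}
Let $n=3$ or $4$. A complete, simply connected, $\frac2n$-stable minimal hypersurface with one end has Euclidean volume growth.
\end{prop}

\begin{proof}
Choose the origin outside $X(M)$. Put $r=|X|$, $s=\langle X,N\rangle/r$, $P=rA$ and $\wt g=r^{-2}g$. Fix the sign of $A$ so that $\nabla^2(r^2/2)=g+sP$. Note that $|\nabla r|^2=1-s^2$. Let $u_0>0$ solve $Lu_0=0$, and let $u=r^{\frac{n-2}2}u_0$. In any $g$-orthonormal frame, the formulas for a conformal change give
\begin{align*}
-\wt\Delta u/u&=\alpha|P|^2-\tfrac14(n-2)^2-\tfrac14(n^2-4)s^2,\\
\wt K_{ij}&=P_{ii}P_{jj}-P_{ij}^2+s(P_{ii}+P_{jj})+1+s^2-r_i^2-r_j^2,
\end{align*}
where $\wt K_{ij}$ is the sectional curvature of $\wt g$. The bi-Ricci curvature $\mathcal B$ of $\wt g$ in the directions $e_1,e_2$ is the sum of $\wt K_{ij}$ over the $2n-3$ pairs $i<j$ with $i\le2$. With $\sigma=P_{11}+P_{22}$ we find
$$
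\mathcal B\ge\begin{cases}-\frac12|P|^2+1+5s^2,&n=3,\\[2pt]
-\frac12|P|^2-\frac14\sigma^2+s\sigma+2+8s^2,&n=4.\end{cases}
$$
Let $a=\frac74$. Then
\begin{equation}\label{biric}
-a\,\wt\Delta u/u+\mathcal B\ge\tfrac14.
\end{equation}
Indeed, for $n=3$ the left side is at least $\frac1{12}|P|^2+\frac9{16}+\frac{45}{16}s^2$. For $n=4$ we have $|P|^2\ge\sigma^2$, so it is at least $\frac14+\frac18(\sigma+4s)^2+\frac34s^2$.

The proper function $\ell_0=\log\big(d(p,\cdot)+r(p)\big)$ satisfies $r\le e^{\ell_0}$ and is $1$-Lipschitz for $\wt g$. Choose a smooth $\ell$ with $|\ell-\ell_0|\le1$ and $|\wt\nabla\ell|\le2$. For large $R$, choose regular values $t_0,t_1$ of $\ell$ with
$$
1<t_0-\log(R+r(p))<2,\qquad8\pi<t_1-t_0<8\pi+1.
$$
On the band $\{t_0<\ell<t_1\}$ put $h=\frac12\cot\frac{\pi(\ell-t_0)}{t_1-t_0}$. Then $|\wt\nabla h|\le\frac18+\frac12h^2$. Let $\Omega_0=\{\ell<t\}$ for a regular value $t\in(t_0,t_1)$. In the metric $\wt g$, minimize
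$$
\int_{\p\Omega}u^a-\int(\chi_\Omega-\chi_{\Omega_0})\,hu^a
$$
among the sets $\Omega$ which agree with $\Omega_0$ outside a compact subset of the band. Since $h\to\pm\infty$ at the two edges and $n\le7$, there is a minimizer with smooth compact boundary inside the band \cite[\S3]{CL2}.

Let $\Sigma$ be a component of $\p\Omega$, with outer normal $\nu$, second fundamental form $\Pi$ and mean curvature $H$ in the metric $\wt g$. Put $\varphi=a\log u$. The first and second variations give $H+\varphi_\nu=h$ and
$$
\int_\Sigma u^a\Big(|\nabla^\Sigma\xi|^2-\big(|\Pi|^2+\wt{\Ric}(\nu,\nu)-\wt\nabla^2\varphi(\nu,\nu)+h_\nu\big)\xi^2\Big)\ge0.
$$
Substitute $\xi=u^{-a/2}\zeta$ and $\wt\nabla^2\varphi(\nu,\nu)=\wt\Delta\varphi-\Delta_\Sigma\varphi-H\varphi_\nu$, and integrate by parts. The terms with tangential derivatives are
$$
|\nabla^\Sigma\zeta|^2+\zeta\langle\nabla^\Sigma\zeta,\nabla^\Sigma\varphi\rangle-\Big(\frac1a-\frac14\Big)\zeta^2|\nabla^\Sigma\varphi|^2\le\frac4{4-a}|\nabla^\Sigma\zeta|^2.
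$$
Hence $\frac{16}9\int_\Sigma|\nabla^\Sigma\zeta|^2\ge\int_\Sigma W\zeta^2$, where
$$
W=-a\,\wt\Delta u/u+\wt{\Ric}(\nu,\nu)+|\Pi|^2+H\varphi_\nu+\varphi_\nu^2/a+h_\nu.
$$
Let $e$ be a unit vector tangent to $\Sigma$. Since $\dim\Sigma\le3$,
$$
|\Pi|^2+H\,\Pi(e,e)-|\Pi e|^2\ge\tfrac12\big(H-\Pi(e,e)\big)^2+H\,\Pi(e,e)\ge\tfrac12H^2.
$$
By the Gauss equation, (\ref{biric}) and $a\le2$, it follows that
$$
W+\Ric_\Sigma(e,e)\ge\tfrac14+\tfrac12(H+\varphi_\nu)^2+h_\nu\ge\tfrac18.
$$

If $n=3$, the choice $\zeta=1$ and the Gauss--Bonnet theorem give $|\Sigma|_{\wt g}\le32\pi$. If $n=4$, we use the following theorem of Antonelli and Xu \cite[Theorem 1]{AX}. Suppose that a closed connected manifold of dimension $d\ge3$ carries a smooth $f>0$ with $\gamma\Delta f\le(\Ric_{\min}-(d-1)\lambda)f$, where $\lambda>0$, $0\le\gamma\le\frac{d-1}{d-2}$, and $\Ric_{\min}$ is the least Ricci eigenvalue. Then its volume is at most $\lambda^{-d/2}|\mathbb S^d|$. Taking for $f$ the first eigenfunction of $-\frac{16}9\Delta_\Sigma-W$, we get $|\Sigma|_{\wt g}\le64|\mathbb S^3|$.

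Let $\Omega'$ be the component of $\Omega$ which contains $D(R)$. Since $M$ has one end, $M\setminus\overline{\Omega'}$ has exactly one unbounded component $U$. Its boundary is a single component $\Sigma$ of $\p\Omega$. Otherwise a loop through $\Omega'$ and $U$ would cross a closed hypersurface exactly once, which is impossible in a simply connected manifold. We have $r\le CR$ on $\Sigma$. Integrating $\Delta r^2=2n$ over the compact set $M\setminus U$ gives
$$
n\vol D(R)\le(\max_\Sigma r)^n\,|\Sigma|_{\wt g}\le CR^n.\qedhere
$$
\end{proof}

\section{$\frac2n$-stability and Bernstein theorems}

We now combine the preceding sections.

\begin{thm}\label{growth}
Let $M^n$, $n\ge3$, be a complete $\frac2n$-stable minimal hypersurface in $\rr^{n+1}$ with Euclidean volume growth. Suppose that $n\le5$, or that
\begin{equation}\label{decay}
\liminf_{R\to\infty}\frac1{R^{n-2\alpha}}\int_{B_R}|A|^{2\alpha}=0.
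\end{equation}
Then $M$ is a hyperplane or a catenoid.
\end{thm}

\begin{proof}
Suppose that $M$ is neither. By Lemma \ref{extrinsic}, $M\in\MM$, and for any $r_j\to\infty$ a subsequence of $M_j=r_j^{-1}M$ is a $\Theta(M)$-sequence. The origin is a blow-up point because $A\not\equiv0$. For $n\le5$ this contradicts Theorem \ref{regular}.

If (\ref{decay}) holds, choose $R_j\to\infty$ with $\e_j=R_j^{2\alpha-n}\int_{B_{R_j}}|A|^{2\alpha}\to0$. Let $t_j\to\infty$ so slowly that $r_j=R_j/t_j\to\infty$ and $t_j^n\e_j\to0$. Then $\int_{B_{t_j}}|A_j|^{2\alpha}=t_j^{n-2\alpha}\e_j\to0$. So the sequence is flat, and this again contradicts Theorem \ref{regular}.
\end{proof}

\begin{thm}\label{main}
Let $n=3$ or $4$. A complete $\frac2n$-stable minimal hypersurface immersed in $\rr^{n+1}$ is a hyperplane or a catenoid.
\end{thm}

\begin{proof}
We may pass to the universal cover, which is noncompact. If it has at least two ends, apply Theorem \ref{ends}. If it has one end, apply Proposition \ref{volume} and Theorem \ref{growth}.
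\end{proof}

The theorem of \cite{HLW} on slabs also extends to all dimensions.

\begin{cor}
Let $M^n$, $n\ge3$, be a complete $\frac2n$-stable minimal hypersurface with Euclidean volume growth. If $x_{n+1}=o(|X|)$ at infinity, then $M$ is a hyperplane or a catenoid.
\end{cor}

\begin{proof}
Otherwise, consider the sequence $r_j^{-1}M$ in the proof of Theorem \ref{growth}. Its limit is supported in $\{x_{n+1}=0\}$, so by the constancy theorem it is a multiple of this hyperplane. By Lemma \ref{cone} the sequence is flat, which contradicts Theorem \ref{regular}.
\end{proof}

Both the dimension bound and the condition (\ref{decay}) in Theorem \ref{growth} are optimal.

\begin{prop}\label{example}
For every $n\ge6$ there is a complete embedded $\frac2n$-stable minimal hypersurface in $\rr^{n+1}$ which is neither a hyperplane nor a catenoid, has Euclidean volume growth, and satisfies $\int_{B_R}|A|^{2\alpha}=O(R^{n-2\alpha})$.
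\end{prop}

\begin{proof}
The integral bound follows from the volume growth by (\ref{stab}) and H\"older's inequality. For $n\ge7$, take a smooth area minimizing hypersurface in $\rr^8$ asymptotic to the Simons cone \cite{HS}, and form its product with $\rr^{n-7}$.

For $n=6$ we check the stability of one of the invariant hypersurfaces studied in \cite{ABPRS}. Let
$$
M=\{(\xi,\xi')\in\rr^4\times\rr^3:\ |\xi'|=y(|\xi|)\},
$$
where $y(x)$ is the smooth even solution of the minimal surface equation
$$
\frac{y''}{1+y'^2}=\frac2y-\frac{3y'}x,\qquad y(0)=1,\quad y'(0)=0.
$$
Put $z=yy'/x$ and $t=x^2/y^2$, and let a dot denote $x\frac d{dx}$. Then $(z,t)\to(\frac12,0)$ as $x\to0$, $y'^2=z^2t$, and
$$
\dot z=2-4z+3tz^2(1-z),\qquad\dot t=2t(1-zt).
$$
Let $(0,x_0)$ be the largest interval on which the solution exists with $z<\frac7{10}$ and $t<\frac53$. On it $x^4(z-\frac12)$ is nondecreasing. So $z\ge\frac12$, and hence $z^2(1-z)\ge\frac18$. The function $Q=z-\frac12-\frac t{16}$ satisfies
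$$
\dot Q+4Q=3t\big(z^2(1-z)-\tfrac18\big)+\tfrac18zt^2\ge0,
$$
so $Q\ge0$. Suppose $x_0<\infty$. Since $0\le y'\le1$, the solution extends beyond $x_0$. If $t(x_0)=\frac53$, then $zt\ge\frac{145}{144}$ and $\dot t<0$ at $x_0$. If $z(x_0)=\frac7{10}$, then $\dot z\le-\frac45+\frac{147}{200}<0$ at $x_0$. Both are impossible, so $x_0=\infty$.

Thus $M$ is properly embedded and diffeomorphic to $\rr^4\times\mathbb S^2$. It has Euclidean volume growth because $0\le y'\le1$. On $M$ we have
$$
\Delta y=\frac2y,\qquad|\nabla y|^2=\frac{y'^2}{1+y'^2},\qquad|A|^2=\frac{(2-3z)^2+3z^2+2}{y^2(1+y'^2)}.
$$
Since $z(t+4)<\frac{119}{30}<4$, it follows that
$$
\Big(\Delta+\frac23|A|^2\Big)y^{-2}=\frac{2z\big(z(t+4)-4\big)}{y^4(1+y'^2)}<0.
$$
Hence $M$ satisfies (\ref{stab}) with $\alpha=\frac23$.
\end{proof}

\begin{rem}
The case $n=5$ without a volume assumption remains open. By Theorems \ref{ends} and \ref{growth}, it is equivalent to Proposition \ref{volume} for $n=5$. There seems to be little room in that statement. On the minimal cone over $\mathbb S^1\times\mathbb S^3$, the function $|X|^{-3/2}$ solves $\Delta u+\frac9{16}|A|^2u=0$. So the universal cover of the regular part of this cone, which has infinite volume in every ball about the vertex, satisfies (\ref{stab}) with $\frac9{16}$ in place of $\frac35$.
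\end{rem}

\end{document}
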